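# Massively Parallel Knapsack Dynamic Programming at Sequential Cost

Claude

*Autonomous unpublished manuscript*

## Abstract

Bellman's dynamic program solves knapsack with $n$ items and capacity $W$ in $O(nW)$ time, in $n$ stages that each wait for the previous one. The known way to remove this dependence is to merge whole tables. A merge is a $(\min,+)$-convolution of length $W$, which for large $W$ costs more than the entire sequential algorithm.

We show that the convolution can be avoided. Knapsack with arbitrary profits can be solved exactly in $\widetilde O(nW)$ work and polylogarithmic depth. In the Massively Parallel Computation (MPC) model it takes $O(\log n)$ rounds, with memory $(nW)^\delta$ per machine and $(nW)^{1+\varepsilon}$ in total, for any constants $\delta,\varepsilon>0$. This follows from a general theorem on dynamic programs that keep track of a budget. The theorem also covers multidimensional knapsack, tree knapsack, and every labeling problem on trees with a constant number of labels and a budget, always with work nearly linear in $W$.

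## 1 Introduction

Many dynamic programs carry a counter. Besides a position in the input, a state records how much of a budget has been spent, and the program stores one value for every possible amount. Knapsack is the standard example: Bellman's algorithm [3] fills $n$ tables of length $W+1$, each from the one before. The same pattern appears on trees, in tree knapsack, $k$-spanning tree and minimum bisection.

The usual way to parallelize such a program is to cut the input into pieces, compute a table for each piece, and merge the tables. Bateni, Behnezhad, Derakhshan, Hajiaghayi and Mirrokni [1] treat their *linear-expressible* problems on trees in this way. A merge is a $(\min,+)$-convolution, for which nothing close to linear time is known. For tables of length $W$, their merging step performs quadratic work and uses total memory $\widetilde O(W^{4/3})$, on machines whose memory is at least about $W^{2/3}$.

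Even for plain knapsack, this leaves a choice between $O(nW)$ work with $n$ dependent stages, and polylogarithmic depth with work far from linear in $W$. We show that polylogarithmic depth is possible with essentially the sequential work. To our knowledge, this is the first such algorithm for knapsack with unrestricted profits.

**Model.** In MPC [15], machines with bounded local memory compute in synchronous rounds. In a round, each machine sends and receives at most as much data as it can store. We also give work and depth bounds on a PRAM. A word holds an index or a sum of costs. Costs are only added and compared, so they may be real numbers if words can hold them.

We describe algorithms for both models at once. A *step* on $z$ records is one of the following:

- a constant-time computation on each record;
- making a prescribed number of copies of each record, where the copies count towards $z$;
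- sorting;
- segmented prefix sums or minima.

A batch of dictionary lookups takes $O(1)$ steps, by sorting the queries together with the dictionary. A step takes $O(1)$ MPC rounds with local memory $z^\delta$ and total memory $O(z)$, for any constant $\delta>0$ [11, 12]. On a PRAM it takes $O(\log z)$ depth and $O(z\log z)$ work [7].

Logarithms are binary. "With high probability" (w.h.p.) means with probability at least $1-z^{-c}$ for any fixed $c$, where $z$ is the size parameter of Theorem 1.

### 1.1 Related Work

Im, Moseley and Sun [14] gave an MPC framework for approximating several dynamic programs on sequences. Bateni et al. [1] gave exact $O(\log n)$-round algorithms on trees. For tables of constant size, Gupta et al. [13] reduced the number of rounds to the logarithm of the diameter. Ding, Gu and Sun [10] give nearly work-efficient parallel versions of many dynamic programs, with depth governed by the depth of the dependency graph.

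Processor-efficient knapsack algorithms, such as that of Lin and Storer [18], spread each table over the processors but still take the items in turn. Merging tables along a balanced tree gives polylogarithmic depth and $O(nW^2)$ work. The color-coding reduction of Cygan et al. [8] lowers the number of full-length convolutions but does not remove them. Algorithms based on the fast Fourier transform, such as those in [2], pay a factor that depends on the profits. General parallel shortest-path algorithms of near-linear work [20] have depth about $\sqrt{nW}$ on the state graph of knapsack, which is worse than $n$ when $W>n$.

Sequentially, tree knapsack takes $O(nW)$ time by a scan in depth-first order (Johnson and Niemi [16]; Cho and Shaw [5]). Kumabe, Maehara and Sin'ya [17] use heavy paths to handle general local constraints in time linear in $W$, for example $O(n^{1.585}W)$ for independent sets. The graphs in Section 6 are versions of these two algorithms.

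We also borrow a sampling argument. Sources are processed in random order, and each explores only the region where it beats the earlier ones. This comes from Cohen's least-element lists [6] and the clusters of Thorup and Zwick [23]. Blelloch, Gu, Shun and Sun [4] run it in parallel batches, but each source still performs its own graph search. Deng, Mao and Zhong [9] use optimal substructure to limit the candidates in unbounded knapsack. Our contribution is to replace all the graph searches by low-depth searches in translated copies of one stored tree.

### 1.2 Organization

Section 2 states the results. Section 3 defines budgeted programs, and Section 4 develops the search procedure. Section 5 proves the main theorem. Section 6 applies it to knapsack and to trees.

## 2 Main Results & Techniques

A *budgeted program* is a directed acyclic graph whose edges have sizes and costs. For every vertex and every total size in a box $B$, it asks for a cheapest path from the first vertex. With $m$ edges, the sequential algorithm takes $O(m|B|)$ time. The *width* is the largest number of earlier vertices that are still needed at any point of the topological order. Section 3 gives the formal definitions.

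> **Theorem 1 (Main Result).** Consider a budgeted program with $N$ vertices, $m$ edges, width $b$ and box $B$, and let $z=b(N+m)|B|$. Its whole table, and an optimal path for any chosen entry, can be computed
>
> 1. in $O(z\log^6 z)$ work and $O(\log^4 z)$ depth;
> 2. in $O(\log(N+m))$ MPC rounds with local memory $z^\delta$ and total memory $O(z^{1+\varepsilon})$, for any constants $\delta,\varepsilon>0$;
> 3. in $O(\log^3 z)$ MPC rounds with local memory $z^\delta$ and total memory $O(z\log^2 z)$.
>
> The output is always correct, and the bounds hold with high probability.

**Proof sketch.** Take knapsack, split the items into halves $L$ and $R$, and solve both recursively. We keep more than the final table of $R$. We keep the shortest-path tree of its state graph, which has $O(|R|W)$ nodes.

To continue from the entry of $L$ with weight $x$, we would need the shortest-path tree that starts at weight $x$. This is the stored tree translated by $x$. So the merge is a competition among up to $W+1$ translates of one tree.

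Examining all translates is too expensive, so we process them in random batches of growing size. The nodes at which a translate beats all earlier batches form a subtree containing the root. We list this subtree in polylogarithmic depth and in work nearly proportional to its size. Each state is improved only polylogarithmically many times, so the merge takes $\widetilde O(|R|W)$ work. ∎

Knapsack has width one, which gives the following.

> **Theorem 2.** The 0/1 and multiple-choice knapsack problems with $n$ items, integer weights, capacity $W$ and arbitrary profits can be solved exactly in $\widetilde O(nW)$ work and polylogarithmic depth. They can also be solved in $O(\log n)$ MPC rounds with local memory $(nW)^\delta$ and total memory $O((nW)^{1+\varepsilon})$. For a constant number of capacities $W_1,\dots,W_d$, the same holds with $\prod_i(W_i+1)$ in place of $W$.

Dynamic programs on trees can be arranged to have logarithmic width. We consider two problems on a rooted tree.

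In the *budgeted subtree* problem, vertices have nonnegative integer sizes, and vertices and edges have costs. For each $t\le W$, we want a cheapest connected subgraph of total size $t$. If the subgraph must contain the root, this is tree knapsack. With unit sizes it is the $k$-spanning tree problem.

In the *budgeted labeling* problem, each vertex $v$ chooses a label $\ell\in\{1,\dots,q\}$. The choice has a nonnegative integer size $w_v(\ell)$. It has a cost $c_v(\ell',\ell)$, possibly infinite, that also depends on the label $\ell'$ of the parent. For each $t\le W$, we want a cheapest labeling of total size $t$. The case $q=2$ includes minimum bisection with vertex weights and knapsack with a tree of conflicts.

> **Theorem 3.** On an $n$-vertex tree given by parent pointers, the budgeted subtree problem can be solved exactly in $\widetilde O(nW)$ work and polylogarithmic depth. For constant $q$, the budgeted labeling problem can be solved exactly in $\widetilde O(n^{\log(q+1)}W)$ work and polylogarithmic depth. In MPC, each takes $O(\log n)$ rounds with local memory $y^\delta$ and total memory $O(y^{1+\varepsilon})$, where $y$ is $nW$ or $n^{\log(q+1)}W$, respectively.

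For tree knapsack and for $q=2$, these work bounds match the sequential bounds cited above up to polylogarithmic factors. The gain over convolution comes when $W$ is large compared with $n$. When $W$ is about $n$, as in bisection with unit vertex weights, we do not improve on [1].

## 3 Dynamic Programming Classes

**Definition 3.1 (Budgeted program).** A budgeted program consists of a directed multigraph on the vertices $1,\dots,N$ and a box
$$B=\{0,\dots,W_1\}\times\dots\times\{0,\dots,W_d\},$$
where $d$ is constant. Every edge goes from a smaller vertex to a larger one. An edge $e$ has a *size* $w(e)\in\mathbb Z_{\ge0}^d$ and a *cost* $c(e)$ of either sign. The size and cost of a path are the sums over its edges.

For a vertex $v$ and $t\in B$, the table entry $D(v,t)$ is the least cost of a path from $1$ to $v$ of size exactly $t$. It is $\infty$ if there is no such path.

**Definition 3.2 (Width).** The width of the program is the maximum, over $i$, of the number of vertices $u\le i$ that have an edge to a vertex larger than $i$.

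An edge is *free* if its size and cost are zero. The next lemma is proved in Appendix A.

**Lemma 3.3.** In $O(1)$ steps, a budgeted program of width $b$ can be turned into one with $N+2m$ vertices, width at most $b+2$, out-degree at most two, and no parallel edges. Paths between original vertices correspond one-to-one, with the same sizes and costs.

In Sections 4 and 5 we assume that the program has this form, and $N$ and $b$ refer to the new program. We add isolated vertices so that $N$ is a power of two. We also add a vertex $0$ with a free edge to vertex $1$. Set
$$Z=2bN|B|=O(z).$$
The algorithm has a parameter $r$, a power of two with $2\le r\le Z$. We write $\lambda=\lceil\log_r Z\rceil$.

## 4 Searching a Tree

A set of nodes in a rooted tree is *closed* if it contains the root and the parent of each of its other members. The goal of this section is to list a closed set that is accessible only through membership tests.

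**Overview.** A search from the root would need as many steps as the height of the tree. We search over intervals of a preorder instead. If the preorder is chosen well, logarithmically many tests decide whether an interval meets the set.

We store a tree $T$ by its parent pointers and a *bracket sequence*. This sequence has an opening and a closing bracket for each node, nested as in a depth-first traversal.

At each internal node, call one child with a largest subtree *heavy* and the others *light* [21]. The subtree of a light child has less than half the nodes of its parent's subtree. Hence a path from the root contains at most $\log|T|$ light nodes. A *heavy-last preorder* is a preorder that always visits the heavy child last. The following lemma is proved in Appendix A.

**Lemma 4.1.** Given a bracket sequence, the subtree sizes and a heavy-last preorder can be computed in $O(1)$ steps on $O(|T|)$ records.

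A *block* is a set of nodes that are consecutive in this preorder. A node of a block is a *top* if it has no parent inside the block.

**Lemma 4.2.** If every node has at most two children, then every block has at most $1+\log|T|$ tops. A closed set meets a block if and only if it contains one of its tops.

*Proof.* Let $a$ be the first node of the block, and let $p\ne a$ be a top with parent $\pi$. Since $\pi$ precedes $p$ and is outside the block, it precedes $a$. The subtree of $\pi$ is consecutive in preorder and contains $p$, so it contains $a$.

Since $a$ precedes $p$, it lies below an earlier child of $\pi$. So $p$ is the second child of $\pi$, and the first child is a light node on the path from the root to $a$. Different tops give different light nodes, which proves the bound.

For the second claim, start at a member of the closed set inside the block, and move to the parent as long as the parent is in the block. This ends at a top that belongs to the set. The converse is immediate. ∎

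**Lemma 4.3.** Let $T$ have at most $Z$ nodes, each with at most two children. An index for $T$ can be built in $O(1)$ steps on $O(\lambda|T|)$ records. With this index, any closed set $U$ can be listed using $O(\lambda)$ steps and $O(\lambda)$ batches of membership tests. Each of them involves $O(r|U|\log Z)$ records besides the index. Any number of searches can share the index and run simultaneously.

*Proof.* For $j=0,\dots,\lambda$, cut the preorder into consecutive blocks of length $r^j$, called the blocks of level $j$. The last block may be shorter. For every level, each node checks whether it is a top of its block. Sorting the answers gives the list of tops of every block, and these lists form the index.

The search starts with the single block of level $\lambda$. It replaces every current block by its at most $r$ sub-blocks, looks up their tops, and tests them. It keeps the sub-blocks that have a top in $U$.

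By Lemma 4.2, the blocks kept at each level are exactly those that meet $U$. There are at most $|U|$ of them, so the next level needs $O(r|U|\log Z)$ tests. The blocks kept at level $0$ are the members of $U$. The index is only read, through batched lookups, so it can be shared. ∎

## 5 Solving Budgeted Programs

### 5.1 Segments and Offers

The *segments* are the intervals obtained by repeatedly halving $\{1,\dots,N\}$. An *entry* of a segment $I$ is a vertex smaller than $\min I$ that has an edge into $I$. A segment has at most $b$ entries.

For an entry $u$ of $I$, define a graph $H(I,u)$ whose nodes are $(u,0)$ and all pairs $(v,t)$ with $v\in I$ and $t\in B$. Let $e$ be an edge from $v'\in I\cup\{u\}$ to $v\in I$. It gives an arc
$$(v',t)\longrightarrow (v,t+w(e))$$
of cost $c(e)$ whenever both pairs are nodes.

Let $f_{I,u}$ denote distances from $(u,0)$ in this acyclic graph. We compute a shortest-path tree $T(I,u)$ on the reachable nodes, together with the distances and a bracket sequence. Every node of this tree has at most two children.

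If $I$ is a single vertex, the tree has at most two nodes and is written down directly. If $I=\{1,\dots,N\}$ and $u=0$, then $f_{I,u}$ is the table $D$. It remains to compute the trees of a segment from those of its halves.

Fix a segment $I$ with first half $L$ and second half $R$, and fix an entry $u$ of $I$. Let $T_L=T(L,u)$ if $u$ is an entry of $L$. Otherwise let $T_L$ be the single node $(u,0)$. This tree already gives the correct distances to all nodes over $L$. We call the pairs in $R\times B$ *targets*.

A *seed* is a node $s=(a,x)$ of $T_L$ such that $a$ is an entry of $R$. The root of $T_L$ can be a seed. Let $g(s)$ be the distance of $s$ in $T_L$. The *tree of $s$* is $T(R,a)$. It is shared by all seeds over $a$ and is never copied in full.

For a non-root node $p=(v,y)$ of this tree with $x+y\in B$, the seed $s$ makes an *offer* of value
$$g(s)+f_{R,a}(v,y)$$
to the target $(v,x+y)$. A seed makes at most one offer to each target. One offer is *better* than another if its value is smaller. Ties are broken by a fixed order of the seeds.

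**Claim 5.1.** For every target $(v,t)$, the distance $f_{I,u}(v,t)$ is the value of the best offer to it, or $\infty$ if it has no offer.

*Proof.* Consider a path from $(u,0)$ to $(v,t)$. Vertex numbers increase along it, so it has a last node $s=(a,x)$ with $a\in L\cup\{u\}$, and all later nodes lie over $R$. The node $s$ is a seed, and the part of the path up to $s$ costs at least $g(s)$.

Subtract $x$ from the second coordinates on the rest of the path. The results lie between $0$ and $t-x$, so we get a path in $H(R,a)$ from $(a,0)$ to $(v,t-x)$. Hence $s$ makes an offer to $(v,t)$ whose value is at most the cost of the original path.

Conversely, suppose that $s=(a,x)$ makes an offer to $(v,t)$. Add $x$ to the second coordinates along the path to $(v,t-x)$ in $T(R,a)$. The results lie between $x$ and $t$, and hence in $B$. Appending this path to the path to $s$ in $T_L$ gives a path in $H(I,u)$ whose cost is the value of the offer. ∎

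Let $s$ be a seed and $A$ a set of other seeds. Define $\mathrm{Win}(s,A)$ to be the following set of nodes in the tree of $s$. It contains the root, and every node at which $s$ makes an offer that is better than all offers from $A$ to the same target.

**Claim 5.2.** The set $\mathrm{Win}(s,A)$ is closed.

*Proof.* Let $p\in\mathrm{Win}(s,A)$ have a parent $p'$ other than the root. Let $e=(v',v)$ be the edge that gives the arc from $p'$ to $p$, and let $(v,t)$ be the target of the offer at $p$. Then $s$ makes an offer at $p'$ to the target $(v',t-w(e))$, and its value is exactly $c(e)$ less than the value at $p$.

Suppose that some $s'=(a',x')\in A$ makes a better offer to $(v',t-w(e))$. Extend the corresponding path in $H(R,a')$ along $e$. This is allowed, because the new second coordinate $t-x'$ lies in $B$. So $s'$ makes an offer to $(v,t)$ whose value exceeds its previous one by at most $c(e)$.

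Ties are broken in the same order at both targets. Therefore $s'$ is also better than $s$ at $(v,t)$, a contradiction. ∎

### 5.2 Merging Two Segments

The procedure below computes $T(I,u)$. It keeps a dictionary $h$ that stores at most one offer for each target, together with the seed and node that made it.

**Algorithm 1.**

1. Let $A_0$ be the set of all seeds. For $i=0,\dots,\lambda-1$, form $A_{i+1}$ by keeping each member of $A_i$ independently with probability $1/r$. Let $A_{\lambda+1}=\emptyset$, and let $h$ be empty.
2. For $i=\lambda,\lambda-1,\dots,0$:
   - For all $s\in A_i\setminus A_{i+1}$ in parallel, list $\mathrm{Win}(s,A_{i+1})$ by Lemma 4.3.
   - For every target that received a listed offer, store the best such offer in $h$.
3. For every seed $s$, let $C_s$ consist of the root of its tree and the nodes whose offers from $s$ are stored in $h$. Attach a copy of $C_s$ to $T_L$, identifying its root with $s$ and every other node with its target.

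**Correctness.** Before iteration $i$, the dictionary holds the best offer from $A_{i+1}$ to each target that has one. This is true at the start. Given this invariant, membership in $\mathrm{Win}(s,A_{i+1})$ is decided by computing one offer and making one lookup in $h$. The set is closed by Claim 5.2, so Lemma 4.3 applies.

The best offer from $A_i$ to a target either comes from $A_{i+1}$ or is listed. Every listed offer beats the stored one. Hence the invariant is preserved.

At the end, $h$ holds the best offers from all seeds, which are the distances by Claim 5.1. Moreover,
$$C_s=\mathrm{Win}(s,A_0\setminus\{s\}),$$
so $C_s$ is a subtree by Claim 5.2. Every reachable target belongs to exactly one attached copy. The result of line 3 is therefore a tree in $H(I,u)$, and its path to each target has the value of the best offer. It is a shortest-path tree, regardless of the random choices.

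**The bracket sequence.** Give the bracket at position $j$ of $T_L$ the key $(j,0)$. For a non-root node of $C_s$, take its two brackets in the tree of $s$. Give the one at position $k\ge1$ the key $(j_s,k)$, where $j_s$ is the position of the opening bracket of $s$ in $T_L$.

Sorting by these keys inserts the brackets of each $C_s$ directly after the opening bracket of $s$. This is a bracket sequence of $T(I,u)$. So line 3, and the construction of the new index, take $O(1)$ steps.

### 5.3 Time and Space Analysis

We handle the segments from the bottom up. All pairs $(I,u)$ with segments of the same length are handled together, in one *phase*. There are $\log N$ phases. The trees for segments of one length have total size at most
$$\sum_I b\,(|I|\,|B|+1)\le 2bN|B|=Z.$$
Likewise, a phase has at most $Z$ seeds and at most $Z$ targets, summed over all its merges.

**Claim 5.3.** With high probability, in every iteration of every merge, each target receives $O(r\log Z)$ listed offers.

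*Proof.* Fix a merge, a target and an iteration $i<\lambda$, and condition on $A_i$. Order the members of $A_i$ that make an offer to the target from best to worst. The listed offers are exactly those that precede the first member of $A_{i+1}$ in this order. The probability that there are at least $j$ of them is at most $(1-1/r)^j\le e^{-j/r}$.

For $i=\lambda$, the number of listed offers is at most $|A_\lambda|$. This is a binomial variable with mean at most $Z/r^\lambda\le1$, so it is $O(\log Z)$ w.h.p.

Take $j$ to be a sufficiently large constant multiple of $r\log Z$. A union bound over at most $Z(\lambda+1)\log N$ choices of target, iteration and phase proves the claim. ∎

*Proof of Theorem 1.* By Claim 5.3, the sets listed in one iteration of a phase have total size $O(rZ\log Z)$ w.h.p., including their roots. By Lemma 4.3, listing them takes $O(\lambda)$ steps on $O(r^2Z\log^2Z)$ records. This bound also covers the dictionaries, the trees and their indices. There are $\lambda+1$ iterations per phase, so the whole algorithm takes
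$$O(\lambda^2\log N)\ \text{ steps on }\ O(r^2Z\log^2Z)\ \text{ records.}$$

For $r=2$, this is $O(\log^3z)$ steps on $O(z\log^2z)$ records, which gives parts 1 and 3.

For part 2, assume $\varepsilon\le1$ and take $r=\Theta(Z^{\varepsilon/3})$. Then $\lambda=O(1)$, and there are $O(\log N)$ steps on $O(z^{1+\varepsilon})$ records. Here $N$ is linear in the number of vertices and edges of the original program.

Finally, an optimal path for an entry consists of the ancestors of its node in the last tree. These are the nodes whose brackets enclose it, so they are found in $O(1)$ steps. ∎

## 6 Concrete Examples: Knapsack and Trees

### 6.1 Knapsack

*Proof of Theorem 2.* Use the vertices $1,\dots,n+1$. For item $i$, with weight $w_i$ and profit $p_i$, put two edges from $i$ to $i+1$. One is free, and the other has size $w_i$ and cost $-p_i$.

The width is one, and $-D(n+1,t)$ is the largest profit of a set of weight exactly $t$. Apply Theorem 1 and take the best $t\in B$.

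For multiple-choice knapsack, use one consecutive pair of vertices per class and one parallel edge per item. For several capacities, use vector sizes. ∎

### 6.2 Budgeted Subtrees

We now prove Theorem 3. An Euler tour and list ranking give a bracket sequence of the input tree in $O(\log n)$ steps [22]. Lemma 4.1 then gives a heavy-last preorder.

Name the vertices by their preorder numbers. Let $\mathrm{next}(i)$ be $i$ plus the number of vertices in the subtree of $i$. A heavy child has the same value of $\mathrm{next}$ as its parent. A *heavy path* is a maximal downward path in which every vertex after the first is heavy.

For each heavy path, with first vertex $a$, build a graph on the positions $a+1,\dots,\mathrm{next}(a)$, taken in *decreasing* order. Its source is $\mathrm{next}(a)$. For every proper descendant $j$ of $a$, add two edges:

- A *take* edge from $j+1$ to $j$. Its size is the size of $j$. Its cost is the cost of $j$ plus the cost of the tree edge above $j$.
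- A free *skip* edge from $\mathrm{next}(j)$ to $j$.

Let $i$ be on the heavy path, so that $\mathrm{next}(i)=\mathrm{next}(a)$. Read a path from the source to $i+1$ backwards. It scans the proper descendants of $i$ in preorder, and at each position it either takes the vertex or skips its whole subtree. A vertex is reached exactly when all its proper ancestors below $i$ have been taken.

These paths therefore correspond one-to-one to the connected subgraphs whose highest vertex is $i$. If $i$ has size $w_i$ and cost $c_i$, the cheapest such subgraph of size $t\ge w_i$ costs
$$c_i+D(i+1,\,t-w_i).$$
We minimize over all vertices $i$. For tree knapsack we use only the root.

To bound the width, consider the cut between positions $j+1$ and $j$. An edge that crosses it starts at $j+1$, or at $\mathrm{next}(i)$ where $i$ is $j$ or an ancestor of $j$. Along the path from the root to $j$, the value of $\mathrm{next}$ changes only at light vertices. So the width is at most $2+\log n$.

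Each tree vertex lies below at most $1+\log n$ first vertices of heavy paths. The graphs thus have total size $O(n\log n)$. Place them one after another, and add a new first vertex with a free edge to each source. This raises the width by at most one. Theorem 1 now applies with $z=O(nW\log^2n)$, which proves the first part of Theorem 3.

### 6.3 Budgeted Labelings

Let $P=(v_1,\dots,v_k)$ be a heavy path, and let $\ell_0$ be a label for the parent of $v_1$. We recursively define a graph $\Gamma(P,\ell_0)$. It has a source, a sink, and vertices $\mathrm{in}(i,\ell)$ and $\mathrm{out}(i,\ell)$ for every $i\le k$ and every label $\ell$. Its edges are as follows, where edges of infinite cost are omitted.

- The source has an edge to $\mathrm{in}(1,\ell)$ of size $w_{v_1}(\ell)$ and cost $c_{v_1}(\ell_0,\ell)$.
- For $i>1$, the vertex $\mathrm{out}(i-1,\ell')$ has an edge to $\mathrm{in}(i,\ell)$ of size $w_{v_i}(\ell)$ and cost $c_{v_i}(\ell',\ell)$.
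- Between $\mathrm{in}(i,\ell)$ and $\mathrm{out}(i,\ell)$, connect in series by free edges one fresh copy of $\Gamma(P',\ell)$ for each heavy path $P'$ that starts at a light child of $v_i$. If there is no such path, use a single free edge.
- Each $\mathrm{out}(k,\ell)$ has a free edge to the sink.

By induction, the paths from the source to the sink correspond one-to-one to the finite-cost labelings of the subtree of $v_1$, with the same size and cost. The graph for the heavy path of the root, with a dummy parent label, therefore solves the problem.

**Width.** Order the vertices as follows. The source comes first. Then, for $i=1,\dots,k$ and within that for $\ell=1,\dots,q$, come $\mathrm{in}(i,\ell)$, its nested copies, and $\mathrm{out}(i,\ell)$. The sink comes last.

A cut lies inside at most $1+\log n$ nested copies. In each of them, a crossing edge starts at the source, at some $\mathrm{out}(i-1,\cdot)$ or $\mathrm{out}(i,\cdot)$ for the current $i$, or at one vertex of the current series connection. The width is therefore $O(q\log n)$.

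**Size.** A tree vertex whose path from the root contains $j$ light vertices is represented in $q^j$ copies. Each copy spends $O(q^2)$ vertices and edges on it. The graph thus has size $O(q^2S(\mathrm{root}))$, where $S(v)=1$ for a leaf and otherwise
$$S(v)=1+S(\text{heavy child of }v)+q\sum_{u\text{ light child of }v}S(u).$$

Let $\alpha=\log(q+1)\ge1$. For $0<y\le x$ we have
$$x^\alpha+qy^\alpha\le(x+y)^\alpha,$$
because $(\rho+1)^\alpha-\rho^\alpha$ is nondecreasing in $\rho=x/y$ and equals $q$ at $\rho=1$.

Let $n_v$ be the number of vertices in the subtree of $v$. Start from the heavy child and apply this inequality once for each light child. By induction,
$$S(v)\le1+(n_v-1)^\alpha\le n_v^\alpha.$$

**Construction.** Compute the number of vertices of each $\Gamma(P,\ell)$ from the bottom up. Then create the copies and assign their positions from the top down. Each pass treats one nesting level at a time, using segmented prefix sums, and takes $O(\log n)$ steps. The edges are determined by these positions.

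For constant $q$, Theorem 1 applies with $z=O(n^\alpha W\log n)$. This completes the proof of Theorem 3. ∎

**Extensions.** An item with up to $\mu$ available copies can be replaced by $O(\log \mu)$ bundles, by binary splitting. Bounded and unbounded knapsack therefore also take $\widetilde O(nW)$ work and polylogarithmic depth.

Theorem 1 also holds when $B$ is a finite abelian group whose operations take constant time. Every sum then lies in $B$, and Claims 5.1 and 5.2 hold without their range checks. For example, a minimum-cost solution of $k$ linear equations over $\mathbb F_2$ in $n$ variables can be found in $\widetilde O(n2^k)$ work and depth polylogarithmic in $n2^k$.

We leave open whether the algorithm can be made deterministic, and whether the factor $b$ in Theorem 1 can be removed. We also do not match the sequential knapsack bounds that are nearly quadratic in the largest item weight [19].

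## Appendix A: Omitted Proofs

### Proof of Lemma 3.3

For each edge $e=(u,v)$, create two vertices $a_e$ and $a'_e$, joined by an edge with the size and cost of $e$. Arrange all vertices in groups, one for each original vertex $v$, in increasing order of $v$. The group of $v$ lists $a_e,a'_e$ for each edge $e$ entering $v$, followed by $v$ itself.

Add two kinds of chains, made of free edges that follow this order:

- For each $u$, an *outgoing chain* starts at $u$ and passes through the vertices $a_e$ of the edges leaving $u$.
- For each $v$, an *incoming chain* passes through the vertices $a'_e$ of the edges entering $v$ and ends at $v$.

All edges go forward, none are parallel, and the out-degrees are at most two. A path between two original vertices with no original vertex in between follows an outgoing chain, crosses one edge $(a_e,a'_e)$, and follows an incoming chain. It therefore represents exactly one original edge, and every original edge is represented once.

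Consider a cut inside the group of $v$, before $v$. An outgoing chain crosses it only if it belongs to a vertex $u<v$ with an edge to some vertex $v'\ge v$. There are at most $b$ such vertices, and each chain crosses the cut once. In addition, at most one edge $(a_e,a'_e)$ and one edge of an incoming chain cross the cut. A cut directly after $v$ is crossed only by outgoing chains, and by at most $b$ of them. So the width is at most $b+2$.

The order and the chains are obtained by sorting the edges by head and by tail. ∎

### Proof of Lemma 4.1

The size of a subtree is half the length of its span in the bracket sequence. Sort the children of each node by subtree size, so that a heavy child comes last. For a non-root node $p$, let $\omega(p)$ be one plus the total size of the subtrees of its earlier siblings. These values are segmented prefix sums. Let $\omega$ be zero at the root.

Counting from zero, the preorder number of a node is the sum of $\omega$ over the node and its ancestors. Write $\omega(p)$ at the opening bracket of $p$ and $-\omega(p)$ at its closing bracket. The required sum is then the prefix sum at the node's opening bracket. ∎
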